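\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{definition}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem*{theorema}{Theorem A}
\newtheorem*{theoremb}{Theorem B}
\newtheorem*{theoremc}{Theorem C}

\newcommand{\kk}{\Bbbk}
\newcommand{\NN}{\mathbb{N}_0}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\II}{\mathbb{I}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\bB}{\mathcal{B}}
\newcommand{\RS}{\boldsymbol{\Delta}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\GG}{{}^{G}_{G}\mathcal{YD}^{\Phi}}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\len}{len}
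\DeclareMathOperator{\GK}{GKdim}

\title{\textbf{Root Systems and Growth of Nichols Algebras\\ in Braided Tensor Categories}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We attach a root system to every tuple of simple objects of a braided tensor category, and deduce that the semi-Cartan graph of a tuple admitting all reflections is a Cartan graph. We then show that polynomial growth of the Nichols algebra forces all reflections to exist. It also forces the Cartan graph to be finite, in every braided tensor category for connected tuples of rank at least three, and in every rank for braided fusion categories of characteristic zero. The latter include $\GG$ for a finite group $G$ with a $3$-cocycle $\Phi$. As applications, we prove the conjecture of Andruskiewitsch, Angiono and Heckenberger on diagonal braidings in arbitrary characteristic, and its analogue over arbitrary groups in characteristic zero. No classification result is used in the proofs of these statements.
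\end{abstract}

\section{Introduction}

Nichols algebras are the main invariants in the classification of pointed Hopf algebras and pointed coquasi-Hopf algebras, whether of finite dimension or of finite Gelfand--Kirillov dimension. The most effective way to estimate their size goes through the Weyl groupoid. It was introduced by Heckenberger for diagonal braidings \cite{Hec} and extended to semisimple Yetter--Drinfeld modules over Hopf algebras in \cite{AHS,HS10}. The combinatorial notions involved are the following; see \cite{HS20}. Let $\II=\{1,\dots,\theta\}$ and let $(\alpha_i)_{i\in\II}$ be the standard basis of $\ZZ^\theta$.

\begin{definition}
A semi-Cartan graph consists of a set $\mathcal X$, involutions $r_i$ of $\mathcal X$ for $i\in\II$, and generalized Cartan matrices $A^X=(a_{ij}^X)$ for $X\in\mathcal X$, such that passing from $X$ to $r_i(X)$ does not change the $i$-th row. Put $s_i^X(\alpha_j)=\alpha_j-a^X_{ij}\alpha_i$. The real roots at $X=X_0$ are the vectors $s_{i_1}^{X_0}\cdots s_{i_l}^{X_{l-1}}(\alpha_j)$, where $X_n=r_{i_n}(X_{n-1})$. The graph is finite if there are finitely many real roots at each point.

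It is a Cartan graph if all real roots lie in $\NN^\theta\cup-\NN^\theta$, and $(r_ir_j)^m(X)=X$ whenever $i\ne j$ and the number $m$ of real roots at $X$ in $\NN\alpha_i+\NN\alpha_j$ is finite. A root system on it is a family of sets $\RS^X=-\RS^X\subseteq\NN^\theta\cup-\NN^\theta$ with $\RS^X\cap\ZZ\alpha_i=\{\pm\alpha_i\}$ and $s_i^X(\RS^X)=\RS^{r_i(X)}$.
\end{definition}

Let $M=(M_1,\dots,M_\theta)$ be a tuple of simple objects and $\bB(M)$ the Nichols algebra of their direct sum. Li and Liu \cite[Theorem C]{LL1} proved that $M$ defines a semi-Cartan graph $\cG(M)$ under three hypotheses: $M$ lies in $\GG$ for a finite group $G$, it admits all reflections, and every entry of every iterated reflection has a finite-dimensional Nichols algebra. In \cite{Li1,LL2} the last hypothesis was removed and a Cartan graph was obtained over any coquasi-Hopf algebra with bijective antipode. Recently Li \cite{Li2} obtained a semi-Cartan graph in any abelian rigid braided monoidal category. Our first result supplies a root system, non-real roots included, in any braided tensor category. Unlike the construction of \cite{HS10}, it does not require tensor powers to be semisimple.

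\begin{theorema}[Theorem \ref{thm:roots}]
Let $M$ be a tuple of simple objects of a braided tensor category. As a graded object, $\bB(M)$ is an ordered tensor product of connected graded Hopf algebras, one supported on each ray of $\NN^\theta$. Let $\RS^M$ consist of the primitive vectors of the rays with a non-trivial factor, and their negatives. If $M$ admits all reflections, then $\cG(M)$ is a Cartan graph and the sets $\RS^P$ form a root system on it. The set $\RS^M$ is finite if and only if $M$ admits all reflections and $\cG(M)$ is finite.
\end{theorema}

To apply the theory one needs to know that all reflections exist and that $\cG(M)$ is finite. Both hold when $\bB(M)$ is finite-dimensional, and one would like to deduce them from $\GK\bB(M)<\infty$. For diagonal braidings this is a conjecture of Andruskiewitsch, Angiono and Heckenberger \cite[Conjecture 1.5]{AAH1}. In characteristic zero it was proved in rank two in \cite{AAH2}, and then in general by Angiono and Garc\'ia Iglesias \cite{AG1,AG2}, through a rank-by-rank study of Dynkin diagrams. Those proofs depend on the braiding being diagonal. A related recent result derives the finiteness of the root system from the Noetherian property \cite{AHV}.

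Our main result does not need a diagonal braiding. Polynomial growth, defined in Section \ref{sec:prel}, follows from finite Gelfand--Kirillov dimension. Two indices $i,j$ are joined by an edge when the double braiding on $M_i\otimes M_j$ is not the identity.

\begin{theoremb}[Theorem \ref{thm:main}]
Let $M$ be a tuple of simple objects of a braided tensor category $\cC$ over an algebraically closed field $\kk$. Suppose that $\bB(M)$ has polynomial growth. Then $M$ admits all reflections. Its Cartan graph is finite in each of the following cases:
\begin{enumerate}
\item[\textup{(1)}] no connected component of $M$ has exactly two vertices;
\item[\textup{(2)}] $\cC$ is a fusion category, and either $\operatorname{char}\kk=0$ or $\cC$ is balanced.
\end{enumerate}
\end{theoremb}

Case (2) covers the setting of \cite{LL1} in all ranks, and there it gives a necessary and sufficient condition for finite Gelfand--Kirillov dimension (Corollary \ref{cor:fusion}). Theorem B also has consequences for ordinary Hopf algebras.

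\begin{theoremc}[Theorem \ref{thm:groups}]
Let $M$ be a tuple of finite-dimensional simple Yetter--Drinfeld modules over an arbitrary group, with $\GK\bB(M)<\infty$. Suppose that $\operatorname{char}\kk=0$, or that all $M_i$ are one-dimensional. Then $M$ admits all reflections and $\cG(M)$ is finite.
\end{theoremc}

Together with the classification of Heckenberger and Vendramin \cite{HV1,HV2}, this has the following consequence in characteristic zero. For a connected tuple of rank at least two whose support generates a non-abelian group, finite Gelfand--Kirillov dimension is equivalent to finite dimension (Corollary \ref{cor:nonabelian}).

One case remains open. We do not prove finiteness for a connected pair in an arbitrary braided tensor category, for example for two Yetter--Drinfeld modules over a general non-semisimple Hopf algebra.

The difficulty in Theorem B is that polynomial growth allows about $\log n$ roots of height at most $n$, and a hyperbolic Weyl group of rank two has just that many real roots. In rank at least three we show that each real root is a difference of two roots at every large scale, unless that scale is already crowded with roots. This produces too many roots. In rank two, a Casimir operator gives a linear relation between lacunary infinite products, and a central limit theorem shows that no such relation exists.

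Several ingredients adapt known ideas. The factorization in Theorem A is a categorical form of the Harder--Narasimhan factorization of graded bialgebras, see Baumann \cite[Section 2]{Bau}, and is related to Kharchenko's PBW theorem \cite{Kh}. For diagonal braidings, the existence of reflections under a growth condition is treated in \cite{AAH1}. The walks in Section \ref{sec:three} are galleries in the restricted arrangements of Cuntz and Lentner \cite{CL}. Proposition \ref{prop:casimir} follows Kac's proof of the denominator formula \cite{Kac}.

Section \ref{sec:prel} collects the results we quote. Section \ref{sec:roots} constructs the root system. Sections \ref{sec:three} and \ref{sec:two} treat rank at least three and rank two, and the second of them ends with the main theorem. Section \ref{sec:app} contains the applications.

\section{Preliminaries}\label{sec:prel}

The field $\kk$ is algebraically closed, of any characteristic. We fix a braided tensor category $\cC$ in the sense of \cite{EGNO}, that is, a locally finite $\kk$-linear abelian rigid braided monoidal category with $\operatorname{End}(\one)=\kk$. We suppress associativity constraints.

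\subsection{Braided tensor categories and growth}

Write $c^2_{X,Y}=c_{Y,X}c_{X,Y}$. We say that $X$ \emph{centralizes} $Y$ if $c^2_{X,Y}=\id$. The objects centralizing a given object are closed under direct sums, tensor products, duals and subquotients. The category is \emph{balanced} if it has a twist, that is, a natural automorphism $\tau$ of the identity with $\tau_{X\otimes Y}=c^2_{X,Y}(\tau_X\otimes\tau_Y)$. On a simple object $\tau$ is a scalar.

The Grothendieck ring $K$ of $\cC$ is commutative and has the involution $[X]^*=[X^*]$. Let $\len$ denote Jordan--H\"older length. The tensor product is exact and a tensor product of non-zero objects is non-zero, so $\len(X\otimes Y)\ge\len X\cdot\len Y$.

A graded object $X=\bigoplus_{\alpha\in\NN^\theta}X_\alpha$ is always assumed to have its components in $\cC$. We put
\[
\ch X=\sum_\alpha[X_\alpha]\,t^\alpha\in K[[t_1,\dots,t_\theta]],
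\]
and we write $|\alpha|$ for the $\ell^1$-norm of $\alpha\in\ZZ^\theta$. The $n$-th component of the Nichols algebra $\bB(V)$ is the image of the quantum symmetrizer on $V^{\otimes n}$, and $\bB(V^*)_n\cong\bB(V)_n^*$; see \cite{Li2}. We grade $\bB(M)$ by $\deg M_i=\alpha_i$. For $J\subseteq\II$, the Nichols algebra of the subtuple $M_J$ is the part of $\bB(M)$ with degrees in $\NN^J=\sum_{j\in J}\NN\alpha_j$.

\begin{definition}
We say that $\bB(M)$ has polynomial growth if $\sum_{|\alpha|\le n}\len\bB(M)_\alpha$ is bounded by a polynomial in $n$.
\end{definition}

Suppose that objects have a dimension, namely the vector space dimension for Yetter--Drinfeld modules or the Frobenius--Perron dimension in a fusion category. Then
\[
\GK\bB(M)=\limsup_n\ \log\Big(\sum_{|\alpha|\le n}\dim\bB(M)_\alpha\Big)\Big/\log n .
\]
Since $\len\le\dim$, finite Gelfand--Kirillov dimension implies polynomial growth.

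\subsection{Hopf algebras and Yetter--Drinfeld modules}

We use the following standard facts about Hopf algebras in braided categories \cite{BLS,Bes,HS20,Tak}, applied to graded objects of $\cC$. A connected graded bialgebra is a Hopf algebra.

\begin{enumerate}
\item[(H1)] A left Hopf module $X$ over a Hopf algebra $H$ is isomorphic to $H\otimes X^{\operatorname{co}H}$.
\item[(H2)] If $H$ has finite length, then $H^*\cong H\otimes I$ for an invertible object $I$. Hence, if $H$ is connected and $\NN$-graded with top degree $d$, then $H_d$ is invertible and $[H_{d-n}]=[H_d][H_n]^*$.
\item[(H3)] If a Hopf algebra $B$ projects onto a Hopf subalgebra $A$, then the right coinvariants $B^{\operatorname{co}A}$ form a Yetter--Drinfeld module over $A$ under the adjoint action, and multiplication $B^{\operatorname{co}A}\otimes A\to B$ is an isomorphism.
\item[(H4)] For any object $W$, the free module $A\otimes W$ is a Yetter--Drinfeld module in which $W$ has trivial coaction. If $W$ is a subobject with trivial coaction of a Yetter--Drinfeld module $Y$, then the action $A\otimes W\to Y$ is a morphism of Yetter--Drinfeld modules.
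\end{enumerate}

Let $A=\bB(V)$, with multiplication $\mu$, and let $Y$ be a left Yetter--Drinfeld module with action $\rho$ and coaction $\delta$. Since $V$ is primitive, the Yetter--Drinfeld condition restricted to $V\otimes Y$ reads
\begin{equation}\label{eq:YD}
\delta\rho=\Big[\mu\otimes\id+(\id\otimes\rho)(c_{V,A}\otimes\id)-(\mu\otimes\id)(\id\otimes c^2_{V,Y})(c_{V,A}\otimes\id)\Big](\id_V\otimes\delta).
\end{equation}

\subsection{Reflections}

From now on $M$ is a tuple of simple objects of $\cC$. It \emph{admits the $i$-th reflection} if, for each $j\ne i$, there is a largest $m=m_{ij}$ with $(\ad M_i)^m(M_j)\ne0$. In that case we put $a^M_{ii}=2$, $a^M_{ij}=-m_{ij}$, and
\[
R_i(M)_i=M_i^*,\qquad R_i(M)_j=(\ad M_i)^{m_{ij}}(M_j)\quad(j\neq i).
\]
It \emph{admits all reflections} if all iterated reflections are defined.

The next theorem is due to Li \cite{Li2} in this generality. See \cite{AHS,HS20} for Hopf algebras and \cite{LL1,LL2} for coquasi-Hopf algebras.

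\begin{thm}\label{thm:refl}
Suppose that $M$ admits the $i$-th reflection, and let $K_i=\bB(M)^{\operatorname{co}\bB(M_i)}$. Then the entries of $R_i(M)$ are simple, and
\[
\bB(R_i(M))\cong\Omega_i(K_i)\#\bB(M_i^*),
\]
where $\Omega_i$ is an equivalence of categories of rational Yetter--Drinfeld modules that leaves underlying objects unchanged. If $M$ admits all reflections, then the isomorphism classes of its iterated reflections, with $r_i[P]=[R_i(P)]$ and $A^{[P]}=(a^P_{ij})$, form a semi-Cartan graph $\cG(M)$.
\end{thm}

The quantum symmetrizer identifies $(\ad M_i)(M_j)$ with the image of $\id-c^2_{M_i,M_j}$. Thus $m_{ij}=0$ exactly when $M_i$ centralizes $M_j$. Otherwise we call the distinct indices $i$ and $j$ \emph{adjacent}. Connectedness of $M$ refers to this graph on $\II$.

\begin{lemma}\label{lem:components}
If $M$ admits all reflections, then $M$ and $R_i(M)$ have the same connected components.
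\end{lemma}

\begin{proof}
Let $J$ be the component of $M$ containing $i$. The entries outside $J$ are unchanged, and those in $J$ stay in the tensor subcategory generated by $M_J$. So every component of $M$ is a union of components of $R_i(M)$. Now use $R_i^2(M)\cong M$.
\end{proof}

\section{The root system of a Nichols algebra}\label{sec:roots}

In this section we define the roots of $M$ without using reflections, and then show that reflections permute them.

\subsection{Factorization along rays}

Let $f$ be a power series in $t_1,\dots,t_\theta$ over a commutative ring, with constant term $1$. It factors uniquely as
\begin{equation}\label{eq:rays}
f=\prod_\beta f_\beta(t^\beta),\qquad f_\beta(0)=1,
\end{equation}
where $\beta$ runs over the primitive vectors of $\NN^\theta$ and $f_\beta$ is a series in one variable $z$. Indeed, the coefficient of $z^n$ in $f_\beta$ is determined by induction on $n|\beta|$. The same induction shows that if $f$ is supported in a convex cone, then $f_\beta=1$ for $\beta$ outside that cone.

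\begin{prop}\label{prop:factor}
Let $B$ be a connected $\NN^\theta$-graded Hopf algebra in $\cC$. There are connected graded Hopf algebras $B^\beta$, supported on $\NN\beta$ for $\beta$ primitive, such that $B\cong\bigotimes_\beta B^\beta$ as graded objects, for a suitable order of the factors.
\end{prop}

\begin{proof}
Choose a real linear form $\ell$ such that the numbers $\ell(\alpha_i)$ are linearly independent over $\mathbb Q$. Two non-zero vectors of $\NN^\theta$ have the same slope $\ell(\alpha)/|\alpha|$ only if they are proportional. For $s\in\mathbb R$ consider the submonoids of $\NN^\theta$
\[
\Gamma_s=\{\ell(\alpha)\ge s|\alpha|\},\qquad \Gamma_s^0=\{\ell(\alpha)=s|\alpha|\},\qquad \Gamma_s^+=\{0\}\cup\{\ell(\alpha)>s|\alpha|\}.
\]
Let $\Delta_{\alpha,\alpha'}:B_{\alpha+\alpha'}\to B_\alpha\otimes B_{\alpha'}$ be the components of the coproduct. Let $A_s$ be the largest graded subobject of $B$ killed by all $\Delta_{\alpha,\alpha'}$ with $\alpha\notin\Gamma_s$. Define $A_s^+$ in the same way from $\Gamma_s^+$. Since $\Gamma_s$ is a monoid, $A_s$ is a subalgebra, and it is supported on $\Gamma_s$.

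Coassociativity says that
\[
(\Delta_{\alpha,\alpha'}\otimes\id)\Delta_{\alpha+\alpha',\alpha''}=(\id\otimes\Delta_{\alpha',\alpha''})\Delta_{\alpha,\alpha'+\alpha''}.
\]
If $\alpha\notin\Gamma_s$, the right side vanishes on $A_s$. Hence $\Delta(A_s)\subseteq A_s\otimes B$. If $\alpha\in\Gamma^0_s$ and $\alpha'\notin\Gamma_s$, then $\alpha+\alpha'\notin\Gamma_s$ and the left side vanishes on $A_s$. Hence $\Delta_{\alpha,\gamma}(A_s)\subseteq A_s\otimes A_s$ for all $\alpha\in\Gamma_s^0$ and all $\gamma$.

Let $H_s$ be the part of $A_s$ with degrees in $\Gamma_s^0$. We obtain a morphism
\[
\delta=\sum_{\alpha\in\Gamma_s^0,\ \gamma}\Delta_{\alpha,\gamma}:A_s\to H_s\otimes A_s,\qquad \delta(H_s)\subseteq H_s\otimes H_s .
\]
It is coassociative and counital. It is multiplicative because a sum of two elements of $\Gamma_s$ lies in $\Gamma_s^0$ only if both do. So $H_s$ is a connected graded Hopf algebra and $A_s$ is a left Hopf module over it. The coinvariants are $A_s^+$, and (H1) gives $A_s\cong H_s\otimes A_s^+$.

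Fix $n$, and let $s_1<\dots<s_p$ be the slopes of the non-zero $\alpha$ with $|\alpha|\le n$. In total degree at most $n$ we have $A_{s_1}=B$, $A^+_{s_j}=A_{s_{j+1}}$ and $A_{s_p}^+=\one$. So $B\cong H_{s_1}\otimes\dots\otimes H_{s_p}$ in these degrees. Take $B^\beta=H_s$, where $s$ is the slope of $\beta$.
\end{proof}

\begin{definition}
Write $\ch\bB(M)=\prod_\beta b^M_\beta(t^\beta)$ as in \eqref{eq:rays}, and put $b^M_{-\beta}=(b^M_\beta)^*$, dualizing the coefficients. The roots of $M$ form the set $\RS^M=\{\beta\in\ZZ^\theta\text{ primitive}:b^M_\beta\text{ is defined and }\ne1\}$. The positive roots are $\RS^M_+=\RS^M\cap\NN^\theta$. We write $\RS^M_1$ for the set of roots $\beta$ such that $b_\beta^M$ has a non-zero linear term.
\end{definition}

We drop the superscript $M$ when it is clear. By Proposition \ref{prop:factor} and uniqueness, $b_\beta(z)=\sum_n[\bB(M)^\beta_{n\beta}]z^n$ for $\beta\in\RS_+$. In particular, its coefficients are classes of objects. Clearly $b_{\alpha_i}=\ch\bB(M_i)$.

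\begin{rmk}\label{rmk:hilbert}\rm
If objects have a dimension, then $b_\beta\ne1$ if and only if $\dim b_\beta\neq1$. So $\RS_+$ can be read off from the factorization \eqref{eq:rays} of the numerical Hilbert series of $\bB(M)$.
\end{rmk}

\subsection{Roots of level one}

Let $J\subset\II$, $k\notin J$ and $A=\bB(M_J)$. Let $L$ be the part of $\bB(M_{J\cup\{k\}})^{\operatorname{co}A}$ with degrees in $\alpha_k+\NN^J$. By (H3) it is a graded Yetter--Drinfeld module over $A$. Put $\Lambda_{J,k}=\RS_1\cap(\alpha_k+\NN^J)$.

\begin{lemma}\label{lem:level}
We have $L=(\ad A)(M_k)$ and $\Lambda_{J,k}=\{\beta:L_\beta\ne0\}$. Every element of $\Lambda_{J,k}$ is reached from $\alpha_k$ by a chain in $\Lambda_{J,k}$ each step of which adds some $\alpha_j$ with $j\in J$.
\end{lemma}

\begin{proof}
The part of $\bB(M)$ with degrees in $\alpha_k+\NN^J$ is $AM_kA=(\ad A)(M_k)\,A$. By (H3), multiplication identifies it with $L\otimes A$. Since $(\ad A)(M_k)\subseteq L$, equality holds. Comparing with \eqref{eq:rays} and cancelling $\ch A$, we find that $[L_\beta]$ is the linear coefficient of $b_\beta$. Finally, $L_\beta=\sum_{j\in J}(\ad M_j)(L_{\beta-\alpha_j})$ for $\beta\ne\alpha_k$.
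\end{proof}

In particular, $M$ admits the $i$-th reflection if and only if $\Lambda_{\{i\},k}$ is finite for all $k\ne i$.

\begin{lemma}\label{lem:path}
Let $j_0,\dots,j_s$ be distinct indices such that $j_a$ and $j_b$ are adjacent exactly when $|a-b|=1$. Then $\alpha_{j_0}+\dots+\alpha_{j_s}\in\RS_1$.
\end{lemma}

\begin{proof}
Take $J=\{j_0,\dots,j_{s-1}\}$ and $k=j_s$. Let $L^a$ be the component of $L$ of degree $\alpha_{j_a}+\dots+\alpha_{j_s}$. This degree does not involve $\alpha_{j_{a-1}}$. So, by \eqref{eq:YD}, the component of $\delta\rho$ from $M_{j_{a-1}}\otimes L^a$ to itself is $\id-c^2$. Therefore the action $M_{j_{a-1}}\otimes L^a\to L^{a-1}$ is non-zero whenever $M_{j_{a-1}}$ does not centralize $L^a$.

We prove by downward induction on $a\geq1$ that $M_{j_{a-1}}$ does not centralize $L^a$. For $a=s$ this is the hypothesis. For $a<s$, the action $M_{j_a}\otimes L^{a+1}\to L^a$ is non-zero by induction, so the simple object $M_{j_a}$ embeds in $L^a\otimes(L^{a+1})^*$. Now $M_{j_{a-1}}$ centralizes $M_{j_{a+1}},\dots,M_{j_s}$, and hence $L^{a+1}$. It does not centralize $M_{j_a}$, so it cannot centralize $L^a$. We conclude that $L^0\ne0$.
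\end{proof}

\subsection{Chambers and the Cartan graph}

\begin{lemma}\label{lem:invariance}
If $M$ admits the $i$-th reflection, then $s_i^M(\RS^M)=\RS^{R_i(M)}$, and $b^{R_i(M)}_{s_i^M\beta}=b^M_\beta$ for all $\beta\in\RS^M$.
\end{lemma}

\begin{proof}
Write $s_i=s_i^M$. Apply Theorem \ref{thm:refl} in the category of $\ZZ^\theta$-graded objects of $\cC$, with $M_j$ in degree $\alpha_j$. Then $R_i(M)_j$ has degree $s_i(\alpha_j)$. Returning to the standard grading of $\bB(R_i(M))$, we get
\[
\ch K_i=\prod_{\beta\ne\alpha_i}b^M_\beta(t^\beta),\qquad s_i(\ch K_i)=\prod_{\beta\ne\alpha_i}b^{R_i(M)}_\beta(t^\beta),
\]
where $s_i$ acts on exponents. Both series are supported on the $s_i$-stable monoid $\NN^\theta\cap s_i(\NN^\theta)$. Uniqueness in \eqref{eq:rays} gives the claim for $\beta\ne\pm\alpha_i$. For $\beta=\pm\alpha_i$ it follows from $\ch\bB(M_i^*)=(\ch\bB(M_i))^*$.
\end{proof}

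Suppose that $M$ admits all reflections. A \emph{chamber} is a pair $Y=(P,(\gamma_j)_{j\in\II})$ obtained from $(M,(\alpha_j))$ by finitely many of the operations
\[
\sigma_i:(P,(\gamma_j))\longmapsto\big(R_i(P),(\gamma_j-a^P_{ij}\gamma_i)\big).
\]
We call the $\gamma_j$ the \emph{simple roots} of $Y$. The simple roots of all chambers are the real roots at $[M]$. Let $\varphi_Y$ be the automorphism $\alpha_j\mapsto\gamma_j$ of $\ZZ^\theta$. By Lemma \ref{lem:invariance},
\begin{equation}\label{eq:chamber}
\varphi_Y(\RS^P)=\RS^M,\qquad b^M_{\varphi_Y\beta}=b^P_\beta,\qquad\text{and in particular}\quad b^M_{\gamma_j}=\ch\bB(P_j).
\end{equation}
Thus real roots lie in $\RS_1$, and the $\gamma_j$ determine $P$ up to isomorphism. Every root is either \emph{$Y$-positive}, that is, in $\sum_j\NN\gamma_j$, or \emph{$Y$-negative}. The operation $\sigma_i$ changes the sign of $\pm\gamma_i$ and of no other root.

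\begin{lemma}\label{lem:walk}
Let $Y$ be a chamber and $i\ne j$. Order $\Pi=\RS\cap(\NN\gamma_i+\NN\gamma_j)$ by angle, from $\gamma_j$ to $\gamma_i$. Put $Y_0=Y$, $Y_1=\sigma_jY_0$, $Y_2=\sigma_iY_1$, and so on alternately. For each integer $1\le s\le|\Pi|$, the set $\Pi$ has an $s$-th smallest element $\beta_s$, and $Y_s$ is obtained from $Y_{s-1}$ by reflecting at $\beta_s$. If $s<|\Pi|$, the simple roots of $Y_s$ with index $i$ or $j$ are $-\beta_s$ and $\beta_{s+1}$. In particular, $\beta_2=\gamma_i-a^P_{ji}\gamma_j$.
\end{lemma}

\begin{proof}
By induction, the $Y_s$-positive roots in the plane of $\gamma_i,\gamma_j$ are the elements of $\Pi\setminus\{\beta_1,\dots,\beta_s\}$ followed, in angular order, by $-\beta_1,\dots,-\beta_s$. The two simple roots in question are the extreme elements of this set. The next reflection is made at the one different from $-\beta_s$.
\end{proof}

\begin{thm}\label{thm:roots}
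Let $M$ be a tuple of simple objects of $\cC$.
\begin{enumerate}
\item[\textup{(1)}] As a graded object, $\bB(M)$ is an ordered tensor product of non-trivial connected graded Hopf algebras supported on the rays $\NN\beta$, $\beta\in\RS^M_+$.
\item[\textup{(2)}] If $M$ admits all reflections, then $\cG(M)$ is a Cartan graph and $(\RS^P)_{[P]}$ is a root system on it.
\item[\textup{(3)}] The set $\RS^M$ is finite if and only if $M$ admits all reflections and $\cG(M)$ is finite. In that case every root is real and
\[
\ch\bB(M)=\prod_{\beta\in\RS_+}\ch\bB(M_\beta)(t^\beta),
\]
where each $M_\beta$ is an entry of an iterated reflection of $M$.
\end{enumerate}
\end{thm}

\begin{proof}
Part (1) is Proposition \ref{prop:factor}.

(2) By Lemma \ref{lem:invariance}, only the relation $(r_ir_j)^m[P]=[P]$ remains to be checked. In Lemma \ref{lem:walk}, suppose that $\Pi$ contains exactly $m<\infty$ real roots. All the $\beta_s$ are real, so $|\Pi|=m$. The first $m$ steps change the sign of all roots in the plane, and the next $m$ steps change it back. So $Y_{2m}$ and $Y$ have the same positive roots, and hence the same set of simple roots. The simple roots with index outside $\{i,j\}$ are unchanged modulo $\gamma_i,\gamma_j$, and $\det\varphi_{Y_{2m}}=\det\varphi_Y$. Hence the labelling is the same too. By \eqref{eq:chamber} the two tuples are isomorphic.

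(3) If $\RS^M$ is finite, then Lemmas \ref{lem:level} and \ref{lem:invariance} show that all reflections exist, and there are finitely many real roots. Conversely, suppose there are finitely many real roots. Starting from $M$, reflect at a simple root lying in $\NN^\theta$ for as long as there is one. Each step changes the sign of a new positive real root, so the process stops. At the end all simple roots lie in $-\NN^\theta$, so every positive root has changed sign. Hence all roots are real, and the product formula follows from \eqref{eq:chamber}.
\end{proof}

\section{Growth in rank at least three}\label{sec:three}

Polynomial growth bounds the number of roots of a given height. We show that in a connected tuple of rank at least three an infinite root system always exceeds this bound.

\subsection{Sparse root systems}

Put $h(r)=\sum_\alpha\len\bB(M)_\alpha\,r^{|\alpha|}$ for $0<r<1$. Applying $\len$ to coefficients, Theorem \ref{thm:roots}(1) gives
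\begin{equation}\label{eq:growth}
h(r)\ge\prod_{\beta\in\RS_+}(\len b_\beta)(r^{|\beta|}).
\end{equation}
If $\bB(M)$ has polynomial growth, there is a number $d$ such that
\begin{equation}\label{eq:poly}
h(1-1/n)\le n^d\qquad\text{for all }n\ge2 .
\end{equation}
Let $N(n)$ be the number of positive $\beta\in\RS_1$ with $|\beta|\le n$. We call $M$ \emph{sparse} if $N(n)=O(\log n)$.

\begin{lemma}\label{lem:sparse}
If $\bB(M)$ has polynomial growth, then $M$ is sparse. If $M$ is sparse, then all the sets $\Lambda_{J,k}$ are finite, $M$ admits all reflections, and all its iterated reflections are sparse.
\end{lemma}

\begin{proof}
Since $(1-1/n)^n\ge1/4$, inequality \eqref{eq:growth} gives $h(1-1/n)\ge(5/4)^{N(n)}$. This proves the first claim. If some $\Lambda_{J,k}$ is infinite, then by Lemma \ref{lem:level} it has an element of every height, so $N(n)\ge n$. Thus a sparse tuple has finite sets $\Lambda_{J,k}$ and admits each reflection. The reflected tuple is sparse by Lemma \ref{lem:invariance}, because $s_i^M$ changes norms by a bounded factor.
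\end{proof}

For the rest of this section, $M$ is sparse and connected and $\theta\ge3$.

\begin{lemma}\label{lem:residue}
For every chamber and all $i\ne j$, the set $\Pi$ of Lemma \ref{lem:walk} is finite.
\end{lemma}

\begin{proof}
Let $Y=(P,(\gamma_l))$. By Lemma \ref{lem:components}, $P$ is connected, so some $k\notin\{i,j\}$ is adjacent to $i$ or $j$ in $P$. The same lemma, applied to the subtuple indexed by $\{i,j,k\}$, shows that this remains true in every $Y_s$.

Suppose that $\Pi$ is infinite. The $k$-th simple root of $Y_s$ is $\gamma_k+m_1\beta_1+\dots+m_s\beta_s$ with $m_l\ge0$. Since a reflection preserves its own row of the Cartan matrix, $-m_s$ and $-m_{s+1}$ are the entries $a_{ik}$ and $a_{jk}$ of $Y_s$, in some order. They are not both zero. So there are infinitely many real roots in $\gamma_k+\NN\gamma_i+\NN\gamma_j$. This contradicts Lemma \ref{lem:sparse} for $P$.
\end{proof}

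\subsection{Walking along a wall}

For a chamber $Y$, let $\nu(Y)$ be the largest norm of its simple roots.

\begin{lemma}\label{lem:wall}
Suppose that $\RS$ is infinite, and let $\alpha$ be a real root. There are chambers $Z_0,Z_1,\dots$ with the following properties.
\begin{enumerate}
\item[\textup{(1)}] The root $\alpha$ is a simple root of every $Z_n$.
\item[\textup{(2)}] The numbers $\nu(Z_n)$ are unbounded.
\item[\textup{(3)}] Up to sign, every simple root of $Z_{n+1}$ is the end of a chain in $\RS_1$ which starts at a simple root of $Z_n$ and whose steps are simple roots of $Z_n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Z_0$ be any chamber with simple root $\alpha$. Suppose that $Z_n=(P,(\gamma_l))$ has been constructed, with $\gamma_i=\alpha$.

We claim that some $\gamma_j$ with $j\ne i$ is $Z_0$-positive. Otherwise each such $\gamma_j$, written in the simple roots of $Z_0$, has a negative coordinate at a simple root other than $\alpha$. So does $\gamma_j-a_{ij}^P\alpha$. Then all simple roots of $\sigma_iZ_n$ are $Z_0$-negative. Thus finitely many reflections have changed the sign of every root, which is impossible since $\RS$ is infinite.

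Choose such a $j$ and apply Lemma \ref{lem:walk} to $Y=Z_n$. The number $m=|\Pi|$ is finite by Lemma \ref{lem:residue}. Put $Z_{n+1}=Y_{m-1}$. Its simple roots are $\beta_m=\alpha$, the root $-\beta_{m-1}$, and one element of $\gamma_k+\NN\gamma_i+\NN\gamma_j$ for each $k\ne i,j$. Lemma \ref{lem:walk} with $i$ and $j$ interchanged gives $\beta_{m-1}=\gamma_j-a^P_{ij}\gamma_i$. So (1) holds, and (3) follows from Lemma \ref{lem:level} for $P$.

The roots $\beta_1,\dots,\beta_{m-1}$ that have become negative are all $Z_0$-positive. Hence the finite set of $Z_0$-positive roots that are $Z_n$-negative grows strictly with $n$. The chambers $Z_n$ therefore have pairwise distinct bases, which proves (2).
\end{proof}

\begin{lemma}\label{lem:pair}
Let $\alpha$ be a simple root of a chamber $Y$, with $|\alpha|<\nu(Y)$. There is a vector $\beta$ such that $\beta$ and $\beta+\alpha$ lie in $\RS_1$, both have norm at most $\theta\nu(Y)$, and $|\beta|\ge\nu(Y)/2$.
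\end{lemma}

\begin{proof}
Let $\alpha=\gamma_i$ and $|\gamma_k|=\nu(Y)$. Take a shortest path $i=j_0,j_1,\dots,j_s=k$ in the graph of the tuple of $Y$. Put $\eta_a=\gamma_{j_1}+\dots+\gamma_{j_a}$ and $\eta_0=0$. By Lemma \ref{lem:path}, both $\eta_a$ and $\eta_a+\alpha$ lie in $\RS_1$ for $a\ge1$. Since $\eta_s-\eta_{s-1}=\gamma_k$, one of $\eta_s,\eta_{s-1}$ has norm at least $\nu(Y)/2$. Take it as $\beta$.
\end{proof}

\begin{thm}\label{thm:three}
If $M$ is sparse and connected and $\theta\ge3$, then $\RS^M$ is finite.
\end{thm}

\begin{proof}
Suppose not, and fix a positive integer $T$. By Theorem \ref{thm:roots}(3) we can choose $T^2$ distinct real roots. For each of them choose a sequence $(Z_n)$ as in Lemma \ref{lem:wall}. Let $x$ be any number exceeding $4\nu(Z_0)$ for all these sequences. We claim that at least $T$ elements of $\RS_1$ have norm in the interval
\[
W(x)=[\,x/4,\ \theta(T+1)x\,].
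\]
In each sequence consider the first $n$ with $\nu(Z_n)\ge x$. Then $n\ge1$ and $\nu(Z_{n-1})<x$.

Suppose that $\nu(Z_n)\ge(T+1)x$ in one of the sequences. Lemma \ref{lem:wall}(3) gives a chain in $\RS_1$ that starts at norm less than $x$, has steps of norm less than $x$, and ends at norm at least $(T+1)x$. It meets each of the intervals $[ax,(a+1)x)$ for $1\le a\le T$, and the claim follows.

Otherwise $x\le\nu(Z_n)<(T+1)x$ in every sequence. Each chosen root $\alpha$ has $|\alpha|<x/4$. By Lemma \ref{lem:pair}, it is a difference of two elements of $\RS_1$ with norms in $W(x)$. A set with $T^2$ distinct differences has at least $T$ elements, so the claim holds again.

The intervals $W(x)$ are disjoint when $x$ runs through a geometric progression with ratio $5\theta(T+1)$. Since $\RS_1=-\RS_1$, we obtain
\[
\liminf_{n\to\infty}\frac{N(n)}{\log n}\ge\frac{T}{2\log(5\theta(T+1))}.
\]
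As $T$ is arbitrary, $M$ is not sparse. This is a contradiction.
\end{proof}

\section{Growth in rank two}\label{sec:two}

In rank two we replace the counting argument by a constraint that the twist imposes on $1/\ch\bB(M)$.

\subsection{The Casimir operator}

\begin{prop}\label{prop:casimir}
Suppose that $\cC$ is balanced, and let $\theta\geq1$ be arbitrary. Put $\tau^\alpha=\prod_i\tau_{M_i}^{n_i}$ for $\alpha=\sum_in_i\alpha_i$. If a simple object $Z$ occurs in the coefficient of $t^\alpha$ in $1/\ch\bB(M)$, then $\tau_Z=\tau^\alpha$.
\end{prop}

\begin{proof}
Let $V=\bigoplus_iM_i$ and $A=\bB(V)$, with antipode $S$. On a graded object, let $\tau'$ be $\tau^{-\alpha}\tau$ in degree $\alpha$. This is again a twist, and $\tau'_V=\id$. For an $\NN^\theta$-graded Yetter--Drinfeld module $(Y,\rho,\delta)$ over $A$ define
\[
U=\rho(S\otimes\id)\delta,\qquad C_Y=(\tau'_Y)^{-1}U .
\]
Compose \eqref{eq:YD} with $\rho(S\otimes\id)$, and use $S\mu=\mu(S\otimes S)c$ and $S|_V=-\id$. The first two terms in the bracket become $\mp\rho(S\otimes\rho)(c_{V,A}\otimes\id)$ and cancel. The third becomes $\rho\big(\id\otimes\rho(S\otimes\id)\big)c^2_{V,A\otimes Y}$. By naturality of the braiding, on $V\otimes Y$ we get
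\[
U\rho=\rho(\id\otimes U)c^2_{V,Y}.
\]
We also have $\tau'_Y\rho=\rho(\id\otimes\tau'_Y)c^2_{V,Y}$. Hence $C_Y$ commutes with the action of $V$, and so it is $A$-linear.

Call $Y$ \emph{good} if $C_Y=\id$. Graded subquotients of good modules are good. Let $Y\ne0$ be good, and let $W$ be its part of lowest total degree $n$. The coaction on $W$ is trivial, so $U=\id$ on $W$, and hence $\tau'_W=\id$. The module $A\otimes W$ of (H4) is good, because its operator $C$ is $A$-linear and is the identity on $W$. The kernel $Y'$ and the cokernel $Y''$ of $A\otimes W\to Y$ are good and vanish in total degree at most $n$, and
\[
\ch Y=\ch A\cdot\ch W+\ch Y''-\ch Y'.
\]
Iterating, $\ch Y/\ch A$ is an integer combination, finite in each degree, of characters of objects on which $\tau'=\id$. Apply this to $Y=\one$.
\end{proof}

\subsection{Linear independence of lacunary products}

Let $\mathbb T$ be the unit circle. A matrix $w\in\mathrm{SL}_2(\ZZ)$ is \emph{hyperbolic} if $|\operatorname{tr}w|>2$. Let $\lambda>1$ be its spectral radius. Its eigenlines are irrational. So for each non-zero $\beta\in\ZZ^2$ the vectors $w^k\beta$, $k\in\ZZ$, are pairwise non-proportional, and
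\begin{equation}\label{eq:orbit}
|w^k\beta|\asymp\lambda^{|k|}.
\end{equation}
Let $\hat w$ be the automorphism of $\mathbb T^2$ defined by $(\hat wx)^\beta=x^{w\beta}$. We use the central limit theorem for toral automorphisms \cite{Leo} in the following form. If $f$ is a real trigonometric polynomial of mean zero, then under Haar measure $n^{-1/2}\sum_{k=1}^nf\circ\hat w^k$ converges in distribution to a centred normal law of variance $\sum_{k\in\ZZ}\int f\cdot(f\circ\hat w^k)$.

\begin{prop}\label{prop:indep}
Let $w$ be hyperbolic. Let $\Sigma_+\subseteq\NN^2$ be a set of primitive vectors such that $\Sigma=\Sigma_+\cup-\Sigma_+$ is a finite union of $w$-orbits. For $1\le a\le e$ and $\beta\in\Sigma$, let $p_{a,\beta}\in\mathbb C[z]$ have constant term $1$. Assume that:
\begin{enumerate}
\item[\textup{(1)}] $p_{a,w\beta}=p_{a,\beta}$, and $p_{a,-\beta}$ is obtained from $p_{a,\beta}$ by conjugating the coefficients;
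\item[\textup{(2)}] for all $a\ne b$ there is a $\beta$ such that $|p_{a,\beta}/p_{b,\beta}|$ is not constant on $\mathbb T$.
\end{enumerate}
Put $H_a(t)=\prod_{\beta\in\Sigma_+}p_{a,\beta}(t^\beta)$. Then $1/H_1,\dots,1/H_e$ are linearly independent over $\mathbb C$.
\end{prop}

\begin{proof}
Only finitely many polynomials occur, so the $H_a$ are holomorphic on the open unit bidisc. Suppose that $\sum_ac_a/H_a=0$, where we may assume that all $c_a\ne0$. At a point where no $H_a$ vanishes, the two terms of largest modulus have ratio of moduli at most $e$. So there is a constant $C_0$ such that at each such point $\big|\log|H_a/H_b|\big|\le C_0$ for some $a\ne b$.

Let $r=1-1/n$, and let $x$ be uniformly distributed on $\mathbb T^2$. Fix $a\ne b$ and put $D_n(x)=\log|H_a(rx)/H_b(rx)|$. It suffices to prove that
\begin{equation}\label{eq:anti}
\operatorname{Prob}(|D_n|\le C_0)\longrightarrow0 .
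\end{equation}

For $0\le\varrho\le1$, let $g_{\beta,\varrho}$ be the function $z\mapsto\log|p_{a,\beta}(\varrho z)/p_{b,\beta}(\varrho z)|$ on $\mathbb T$, minus its mean. Up to a constant, $\log|1-uz|$ has Fourier series $-\operatorname{Re}\sum_{l\ge1}\tilde u^lz^l/l$, where $\tilde u=u$ if $|u|\le1$ and $\tilde u=1/\bar u$ otherwise. Hence $\varrho\mapsto g_{\beta,\varrho}$ is continuous from $[0,1]$ to $L^2(\mathbb T)$ and $\|g_{\beta,\varrho}\|_2=O(\varrho)$, uniformly in $\beta$. We have
\[
D_n-\mathbb ED_n=\sum_{\beta\in\Sigma_+}g_{\beta,r^{|\beta|}}(x^\beta).
\]
The summands are orthogonal, since their Fourier series are supported on the disjoint sets $\ZZ\beta\setminus\{0\}$.

Put $f_\beta(x)=g_{\beta,1}(x^\beta)$. By (1), $f_{-\beta}=f_\beta$ and $f_{w\beta}=f_\beta\circ\hat w$. Let $f$ be the sum of the $f_\gamma$, where $\gamma$ runs over representatives of the $w$-orbits on $\Sigma/\pm$. The functions $f\circ\hat w^k$ are pairwise orthogonal, and $f\ne0$ by (2). With $m=\lfloor\log n/\log\lambda\rfloor$, we claim that
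\begin{equation}\label{eq:approx}
\Big\|D_n-\mathbb ED_n-\sum_{|k|\le m}f\circ\hat w^k\Big\|_2^2=o(m).
\end{equation}
By orthogonality we may estimate each $\beta=\pm w^k\gamma$ separately, using \eqref{eq:orbit}. Fix $L\geq1$.
\begin{itemize}
\item If $|k|\le m-L$, then $r^{|\beta|}\ge1-O(\lambda^{-L})$. The error in this term is at most $\varepsilon(L)$, where $\varepsilon(L)\to0$ as $L\to\infty$.
\item There are $O(L)$ terms with $m-L<|k|\le m$, and each is bounded.
\item If $|k|>m$, then $r^{|\beta|}\le\exp(-c\lambda^{|k|-m})$ for a constant $c>0$. These terms contribute $O(1)$ in total.
\end{itemize}
The left side of \eqref{eq:approx} is therefore $O(m\,\varepsilon(L)^2+L)$ for every $L$, which proves the claim.

Let $\tilde f$ be a symmetric finite truncation of the Fourier series of $f$. The functions $\tilde f\circ\hat w^k$ are pairwise orthogonal, and so are the functions $(f-\tilde f)\circ\hat w^k$. Thus $(2m+1)^{-1/2}\sum_{|k|\le m}\tilde f\circ\hat w^k$ tends to a normal law of variance $\|\tilde f\|_2^2$, and it differs from the corresponding sum for $f$ by $\|f-\tilde f\|_2$ in $L^2$. Let $\tilde f\to f$ and use \eqref{eq:approx}. We find that $(D_n-\mathbb ED_n)/\sqrt{2m+1}$ tends to a normal law of variance $\|f\|_2^2>0$. The limit has a continuous distribution function, so the distribution functions converge uniformly, and \eqref{eq:anti} follows.
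\end{proof}

\subsection{Main theorem}

\begin{prop}\label{prop:two}
Let $\cC$ be a balanced fusion category and $M=(M_1,M_2)$. If $\bB(M)$ has polynomial growth, then $\RS^M$ is finite.
\end{prop}

\begin{proof}
By Lemma \ref{lem:sparse}, $M$ is sparse and admits all reflections. Suppose that $\RS$ is infinite.

\textbf{Step 1: a hyperbolic symmetry.} The chambers $Y_s$ of Lemma \ref{lem:walk}, starting at $M$, have pairwise distinct bases. Since $\cC$ has finitely many simple objects, $r_1r_2$ permutes a finite set. So the tuple of $Y_{2l}$ is isomorphic to $M$ for some $l\ge1$. Put $w=\varphi_{Y_{2l}}\in\mathrm{SL}_2(\ZZ)$. Then $\varphi_{Y_{2lk}}=w^k$ for $k\geq0$, so $w$ has infinite order. By \eqref{eq:chamber}, $w$ preserves $\RS$ and $b_{w\beta}=b_\beta$.

If $|\operatorname{tr}w|=2$, then $w^2=1+u$ with $u\ne0$ and $u^2=0$. Choose $i$ with $u\alpha_i\ne0$. The vectors $\alpha_i+k\,u\alpha_i$ all lie in $\RS_1$, contradicting sparseness. Hence $w$ is hyperbolic.

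\textbf{Step 2: finitely many orbits.} Identify $\RS/\pm$ with $\RS_+$. On a $w$-orbit $O$, the series $\len b_\beta$ does not depend on $\beta$. Let $l_O\in[2,\infty]$ be its value at $z=1$. For fixed $0<z_0<1$, \eqref{eq:orbit} shows that $(1-1/n)^{|\beta|}\ge z_0$ for $2\log n/\log\lambda+O(1)$ elements $\beta\in O$. Apply \eqref{eq:growth} and \eqref{eq:poly} to any finite set of orbits, let $n\to\infty$, and then let $z_0\to1$. This gives
\[
\frac2{\log\lambda}\sum_O\log l_O\le d .
\]
So there are finitely many orbits, and every $b_\beta$ is a polynomial.

\textbf{Step 3: a linear relation.} The object $M_1$ does not centralize $M_2$, since otherwise Lemma \ref{lem:walk} would give $\RS_+=\{\alpha_1,\alpha_2\}$. By semisimplicity, $M_1\otimes M_2$ has a simple summand $Z$ with $\tau_Z\ne\tau_{M_1}\tau_{M_2}$. Finitely generated abelian groups are residually finite. So there is an integer $E\ge1$ such that $\tau^\alpha\ne\tau_Z$ whenever $\alpha\equiv(1,1)\bmod E$. Replace $w$ by a power that is congruent to the identity modulo $E$.

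The algebra $K\otimes\mathbb C$ is semisimple, and each of its characters satisfies $\chi(y^*)=\overline{\chi(y)}$ for $y\in K$ \cite[Chapter 3]{EGNO}. Write the functional ``multiplicity of $Z$'' as $\sum_\chi e_\chi\chi$. Consider pairs $\psi=(\chi,\zeta)$, where $\zeta=(\zeta_1,\zeta_2)$ consists of complex $E$-th roots of unity, and put
\[
p_{\psi,\beta}(z)=\chi(b_\beta)(\zeta^\beta z),\qquad H_\psi(t)=\prod_{\beta\in\RS_+}p_{\psi,\beta}(t^\beta),\qquad c_\psi=\frac{e_\chi}{E^2\zeta_1\zeta_2}.
\]
Then $\sum_\psi c_\psi/H_\psi$ records the multiplicity of $Z$ in the coefficients of $1/\ch\bB(M)$ in the degrees $\alpha\equiv(1,1)\bmod E$. By Proposition \ref{prop:casimir},
\begin{equation}\label{eq:relation}
\sum_\psi c_\psi/H_\psi=0 .
\end{equation}

\textbf{Step 4: the contradiction.} Condition (1) of Proposition \ref{prop:indep} holds for the $p_{\psi,\beta}$. We check (2) for distinct series $H_\psi$. Let $\beta\in\RS_+$ and $m=\deg b_\beta$. Since $b_\beta$ is the character of a Hopf algebra of finite length, (H2) shows that $p=p_{\psi,\beta}$ has a leading coefficient $p_m$ of modulus one, and that $p_{m-n}=p_m\overline{p_n}$. Hence
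\[
|p(z)|^2=p(z)^2/(p_mz^m)\qquad\text{on }\mathbb T.
\]
If $|p_{\psi,\beta}/p_{\psi',\beta}|$ is constant on $\mathbb T$, then $(p_{\psi,\beta}/p_{\psi',\beta})^2$ is constant. Both polynomials have constant term $1$, so they are equal. This proves (2).

By Proposition \ref{prop:indep} and \eqref{eq:relation}, the $c_\psi$ sum to zero over each class of pairs $\psi$ with the same $H_\psi$. The number $\chi([M_i])\zeta_i$ is the coefficient of $t_i$ in $H_\psi$, so it is constant on each class. Therefore
\[
0=\sum_\psi c_\psi\,\chi([M_1])\zeta_1\,\chi([M_2])\zeta_2=\sum_\chi e_\chi\,\chi([M_1\otimes M_2]).
\]
The right side is the multiplicity of $Z$ in $M_1\otimes M_2$, which is not zero.
\end{proof}

\begin{thm}\label{thm:main}
Let $M$ be a tuple of simple objects of $\cC$ such that $\bB(M)$ has polynomial growth. Then $M$ admits all reflections. The Cartan graph $\cG(M)$ is finite in each of the following cases:
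\begin{enumerate}
\item[\textup{(1)}] no connected component of $M$ has exactly two vertices;
\item[\textup{(2)}] $\cC$ is a fusion category, and either $\operatorname{char}\kk=0$ or $\cC$ is balanced.
\end{enumerate}
\end{thm}

\begin{proof}
The first statement is Lemma \ref{lem:sparse}. For the second we first reduce to connected tuples. For a component $J$, the subalgebra $\bB(M_J)$ has polynomial growth. If $\RS^{M_J}$ is finite, a finite sequence of reflections in $J$ makes all simple roots indexed by $J$ negative, and it leaves the other simple roots unchanged. If this holds for every component, we reach a chamber whose simple roots are all negative. Then $\RS^M$ is finite.

So let $M$ be connected. Rank one is trivial, and rank at least three is Theorem \ref{thm:three}. Rank two in a balanced fusion category is Proposition \ref{prop:two}.

Finally, let $\cC$ be any braided fusion category of characteristic zero, and let $\widetilde\cC\to\cC$ be its pivotal cover \cite[Remark 3.1]{ENO}. The objects of the fusion category $\widetilde\cC$ are objects $X$ of $\cC$ together with suitable isomorphisms $X\to X^{**}$, and every simple object lifts to a simple object. The braiding lifts by naturality, so $\widetilde\cC$ is braided and pivotal, hence balanced. A lift of $M$ has the same Hilbert series as $M$. By Remark \ref{rmk:hilbert} it has the same roots, and Proposition \ref{prop:two} applies.
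\end{proof}

\section{Applications}\label{sec:app}

We first return to the setting of \cite{LL1}, and then pass to braidings that need not come from a fusion category.

\subsection{A criterion for finite Gelfand--Kirillov dimension}

\begin{cor}\label{cor:fusion}
Let $\cC$ be as in Theorem \ref{thm:main}\textup{(2)}, for instance $\cC=\GG$ with $G$ finite and $\operatorname{char}\kk=0$. Then $\GK\bB(M)<\infty$ if and only if the following three conditions hold:
\begin{enumerate}
\item[\textup{(1)}] $M$ admits all reflections;
\item[\textup{(2)}] $\cG(M)$ is finite;
\item[\textup{(3)}] $\GK\bB(P_i)<\infty$ for every iterated reflection $P$ of $M$ and every $i$.
\end{enumerate}
If these hold and $\cG(M)$ is standard, that is, has only one Cartan matrix, then $A^M$ is of finite type.
\end{cor}

\begin{proof}
Finite Gelfand--Kirillov dimension implies (1) and (2) by Theorem \ref{thm:main}. Given (1) and (2), Theorem \ref{thm:roots}(3) and \eqref{eq:chamber} express the Hilbert series of $\bB(M)$ as a finite product whose factors are the Hilbert series of the $\bB(P_i)$, evaluated at monomials. Each of these occurs. Such a product has polynomial growth exactly when every factor does. In the standard case the real roots are those of the Kac--Moody algebra of $A^M$, and they are finite in number only in finite type \cite{Kac}.
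\end{proof}

\subsection{Nichols algebras over arbitrary groups}

Let $\mathcal D$ be either the category of finite-dimensional vector spaces or, if $\operatorname{char}\kk=0$, that of finite-dimensional Yetter--Drinfeld modules over a finite group. It is a balanced fusion category whose twist has finite order. Given scalars $q_{ij}\in\kk^\times$, let $q$ be the bicharacter of $\ZZ^\theta$ with $q(\alpha_i,\alpha_j)=q_{ij}$. Let $\mathcal D^q$ be the category of finitely supported $\ZZ^\theta$-graded objects of $\mathcal D$, with the braiding multiplied by $q$. It is balanced, with twist $q(\gamma,\gamma)\tau_X$ on an object $X$ in degree $\gamma$.

\begin{lemma}\label{lem:rescale}
Let $M$ be a tuple in $\mathcal D^q$ such that $M_i$ is a simple object of $\mathcal D$ placed in degree $\alpha_i$. If $\GK\bB(M)<\infty$, then $\RS^M$ is finite.
\end{lemma}

\begin{proof}
By Theorem \ref{thm:main} and its proof we may assume that $\theta=2$ and that all reflections exist. Suppose that there are infinitely many real roots. For a positive real root $\gamma$ we have $b_\gamma=\ch\bB(P)$, where $P$ is a simple object $X$ of $\mathcal D$ placed in degree $\gamma$.

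If $b_\gamma$ is not a polynomial, then all its coefficients are non-zero, so $(\len b_\gamma)(z)\ge1/(1-z)$. By \eqref{eq:growth} and \eqref{eq:poly}, this happens for only finitely many $\gamma$. If $b_\gamma$ is a polynomial, then $1/b_\gamma\ne1-[P]z$, so $1/b_\gamma$ has a non-zero term of some degree $n\ge2$. Proposition \ref{prop:casimir}, applied to the one-element tuple $(P)$, gives a simple $Z\in\mathcal D$ with
\[
q(\gamma,\gamma)^{n^2}\tau_Z=\big(q(\gamma,\gamma)\tau_X\big)^n .
\]
Hence $q(\gamma,\gamma)$ is a root of unity.

Regard $\gamma\mapsto q(\gamma,\gamma)$ as a binary quadratic form with values in the $\mathbb Q$-vector space $\kk^\times/\text{torsion}$. It vanishes on three pairwise non-proportional vectors, so it is zero. Thus $q_{11}$, $q_{22}$ and $q_{12}q_{21}$ are $E$-th roots of unity for some $E$.

Replacing $(q_{12},q_{21})$ by $(q_{12}q_{21},1)$ conjugates the braid group actions on tensor powers by a rescaling of the summands $M_{i_1}\otimes\dots\otimes M_{i_n}$. So it does not change the Hilbert series. The new bicharacter factors through $(\ZZ/E)^2$, and the new tuple can be realized in the balanced fusion category of $(\ZZ/E)^2$-graded objects of $\mathcal D$. Proposition \ref{prop:two} and Remark \ref{rmk:hilbert} now show that $\RS^M$ is finite, a contradiction.
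\end{proof}

\begin{thm}\label{thm:groups}
Let $G$ be any group, and let $M$ be a tuple of finite-dimensional simple Yetter--Drinfeld modules over $G$ with $\GK\bB(M)<\infty$. Suppose that $\operatorname{char}\kk=0$, or that all $M_i$ are one-dimensional. Then $M$ admits all reflections and $\cG(M)$ is finite.
\end{thm}

\begin{proof}
By Theorem \ref{thm:roots}(3), it suffices to show that $\RS^M$ is finite. If all $M_i$ are one-dimensional, apply Lemma \ref{lem:rescale} to vector spaces and use Remark \ref{rmk:hilbert}.

Now let $\operatorname{char}\kk=0$. Let $G_0$ be the normal subgroup generated by the support of $V=\bigoplus_iM_i$. It acts by conjugation on this finite generating set, so its centre has finite index. By Schur's theorem, $[G_0,G_0]$ is finite. Choose a torsion-free central subgroup $A$ of finite index in $G_0$. Then $A\cap[G_0,G_0]=1$.

The socle of $M_i$ as a Yetter--Drinfeld module over $G_0$ is $G$-stable, so $M_i$ is semisimple over $G_0$. Decompose all the $M_i$ into simple Yetter--Drinfeld modules $V_1,\dots,V_p$ over $G_0$. The group $A$ acts on $V_j$ by a character. This extends to a character $\chi_j$ of $G_0$, because $A$ embeds in the abelianization and $\kk^\times$ is divisible.

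Twisting the action on $V_j$ by $\chi_j^{-1}$ gives a Yetter--Drinfeld module $X_j$ over the finite group $G_0/A$. It is simple, since conjugacy classes of $G_0$ inject into $G_0/A$. The braiding on $V_i\otimes V_j$ is that of $X_i\otimes X_j$ multiplied by $q_{ij}=\chi_j(g_i)$, where $g_i$ is any element of the support of $V_i$.

By Lemma \ref{lem:rescale}, the Hilbert series of $\bB(V)$ in $p$ variables is a finite product of series in single monomials. The same then holds for its specialization to $\theta$ variables. By Remark \ref{rmk:hilbert}, $\RS^M$ is finite.
\end{proof}

The one-dimensional case of Theorem \ref{thm:groups} is \cite[Conjecture 1.5]{AAH1}. In characteristic zero it is the theorem of \cite{AAH2,AG1,AG2}.

For the last application we quote the following result of Heckenberger and Vendramin, \cite[Theorem 2.1]{HV1} for $\theta=2$ and \cite[Theorem 2.5]{HV2} for $\theta\ge3$. Let $M$ be a connected tuple of $\theta\ge2$ finite-dimensional simple Yetter--Drinfeld modules over a non-abelian group generated by their supports. Then $\bB(M)$ is finite-dimensional if and only if $M$ admits all reflections and its Weyl groupoid is finite. These papers list all such tuples.

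\begin{cor}\label{cor:nonabelian}
Let $M$ be a connected tuple of $\theta\ge2$ finite-dimensional simple Yetter--Drinfeld modules over a non-abelian group generated by their supports. Assume that $\operatorname{char}\kk=0$ or $\theta\ge3$. Then $\GK\bB(M)<\infty$ if and only if $\dim\bB(M)<\infty$, that is, if and only if $M$ appears in the lists of \cite{HV1,HV2}.
\end{cor}

\begin{proof}
Suppose that $\GK\bB(M)<\infty$. By Theorem \ref{thm:groups} or Theorem \ref{thm:main}(1), $M$ admits all reflections and has finitely many real roots. A chamber is determined up to isomorphism by its simple roots, so the Weyl groupoid is finite. The quoted result gives $\dim\bB(M)<\infty$. The converse is clear.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{AAH1} N. Andruskiewitsch, I. Angiono, I. Heckenberger, \emph{On finite GK-dimensional Nichols algebras over abelian groups}, Mem. Amer. Math. Soc. 271 (2021), no. 1329.

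\bibitem{AAH2} N. Andruskiewitsch, I. Angiono, I. Heckenberger, \emph{On finite GK-dimensional Nichols algebras of diagonal type}, arXiv:1803.08804.

\bibitem{AHS} N. Andruskiewitsch, I. Heckenberger, H.-J. Schneider, \emph{The Nichols algebra of a semisimple Yetter--Drinfeld module}, Amer. J. Math. 132 (2010), 1493--1547.

\bibitem{AHV} N. Andruskiewitsch, I. Heckenberger, L. Vendramin, \emph{On Noetherian pointed Hopf algebras}, arXiv:2608.15856.

\bibitem{AG1} I. Angiono, A. Garc\'ia Iglesias, \emph{On finite GK-dimensional Nichols algebras of diagonal type: rank 3 and Cartan type}, arXiv:2106.10143.

\bibitem{AG2} I. Angiono, A. Garc\'ia Iglesias, \emph{Finite GK-dimensional Nichols algebras of diagonal type and finite root systems}, arXiv:2212.08169.

\bibitem{BLS} A. Barvels, S. Lentner, C. Schweigert, \emph{Partially dualized Hopf algebras have equivalent Yetter--Drinfel'd modules}, J. Algebra 430 (2015), 303--342.

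\bibitem{Bau} P. Baumann, \emph{On Mirkovi\'c--Vilonen polytopes}, arXiv:2401.10340.

\bibitem{Bes} Yu. Bespalov, \emph{Crossed modules and quantum groups in braided categories}, Appl. Categ. Structures 5 (1997), 155--204.

\bibitem{CL} M. Cuntz, S. Lentner, \emph{A simplicial complex of Nichols algebras}, Math. Z. 285 (2017), 647--683.

\bibitem{EGNO} P. Etingof, S. Gelaki, D. Nikshych, V. Ostrik, \emph{Tensor Categories}, Math. Surveys Monogr. 205, Amer. Math. Soc., 2015.

\bibitem{ENO} P. Etingof, D. Nikshych, V. Ostrik, \emph{On fusion categories}, Ann. of Math. 162 (2005), 581--642.

\bibitem{Hec} I. Heckenberger, \emph{The Weyl groupoid of a Nichols algebra of diagonal type}, Invent. Math. 164 (2006), 175--188.

\bibitem{HS10} I. Heckenberger, H.-J. Schneider, \emph{Root systems and Weyl groupoids for Nichols algebras}, Proc. Lond. Math. Soc. 101 (2010), 623--654.

\bibitem{HS20} I. Heckenberger, H.-J. Schneider, \emph{Hopf Algebras and Root Systems}, Math. Surveys Monogr. 247, Amer. Math. Soc., 2020.

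\bibitem{HV1} I. Heckenberger, L. Vendramin, \emph{The classification of Nichols algebras over groups with finite root system of rank two}, J. Eur. Math. Soc. 19 (2017), 1977--2017.

\bibitem{HV2} I. Heckenberger, L. Vendramin, \emph{A classification of Nichols algebras of semisimple Yetter--Drinfeld modules over non-abelian groups}, J. Eur. Math. Soc. 19 (2017), 299--356.

\bibitem{Kac} V. Kac, \emph{Infinite-Dimensional Lie Algebras}, 3rd ed., Cambridge Univ. Press, 1990.

\bibitem{Kh} V. Kharchenko, \emph{A quantum analog of the Poincar\'e--Birkhoff--Witt theorem}, Algebra and Logic 38 (1999), 259--276.

\bibitem{Leo} V. P. Leonov, \emph{On the central limit theorem for ergodic endomorphisms of compact commutative groups}, Dokl. Akad. Nauk SSSR 135 (1960), 258--261.

\bibitem{Li1} B. Li, \emph{On the Cartan graphs of Nichols algebras over coquasi-Hopf algebras}, arXiv:2607.05065.

\bibitem{Li2} B. Li, \emph{Reflections of Nichols algebras in braided monoidal categories}, arXiv:2611.08900.

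\bibitem{LL1} B. Li, G. Liu, \emph{Reflection of Nichols algebras over coquasi-Hopf algebras}, arXiv preprint, December 2025.

\bibitem{LL2} B. Li, G. Liu, \emph{Reflection theory and Cartan graphs of Nichols algebras over coquasi-Hopf algebras}, arXiv:2602.07946.

\bibitem{Tak} M. Takeuchi, \emph{Finite Hopf algebras in braided tensor categories}, J. Pure Appl. Algebra 138 (1999), 59--82.

\end{thebibliography}
\end{document}
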